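\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\begin{document}
\title[Spaces of finite order with a given spectral function]{Strings and de Branges spaces of finite order with a given spectral function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a spectral measure of polynomial growth satisfying a logarithmic integral condition, all chains of de Branges spaces of finite order are determined. They are indexed by real polynomials. For power measures this yields the complete list of local limits of unitary ensembles with smooth potentials.
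\end{abstract}
\maketitle

\section{Introduction}

Let $m$ be a string of entrance type, that is, a non-decreasing function with $\int_{-\infty}^{a}|x|\,dm(x)<\infty$. Let $\varphi_z$ be the solution of
\[
-\frac{d}{dm}\frac{d}{dx}\varphi_z=z\varphi_z,\qquad \varphi_z(-\infty)=1,
\]
and let $\sigma$ be a spectral measure of $m$. For a fixed $a$ the transforms
\[
\widehat f(z)=\int_{-\infty}^{a}f(x)\varphi_z(x)\,dm(x),\qquad f\in L^2(dm),
\]
form a Hilbert space of entire functions whose norm is that of $L^2(\sigma)$. It is a de Branges space, and as $a$ varies one obtains a chain of such spaces. Conversely, every de Branges space in $L^2(\sigma)$ is produced in a similar way by a canonical system with spectral measure $\sigma$ \cite[Theorem 40]{dB}. So the inverse spectral problem amounts to finding the de Branges spaces in $L^2(\sigma)$.

Krein solved this problem for strings with a regular left boundary (see \cite{KK}), and Kasahara \cite{Ka} showed that the solution depends continuously on $\sigma$. Kotani \cite{K1,K2} proved that every measure of polynomial growth on $[0,\infty)$ belongs to exactly one string of entrance type, up to translation, and found when this correspondence is continuous. Limit theorems then follow by scaling, because the limiting spectral function $\xi^\alpha$ has only one such string. Measures of polynomial growth on the whole line were treated by Langer--Woracek \cite{LW} and by Eichinger--Luki\'c--Woracek \cite{ELW}. The latter used the correspondence to characterize the regularly varying scaling limits of the Christoffel--Darboux kernels of a fixed measure.

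Each of these theorems selects one chain by restricting the singularity at the left boundary. A spectral measure, however, can be defined whenever there is a suitable solution which is entire in $z$ \cite{GZ,KST,Li}, and in this generality uniqueness fails. For instance, the Paley--Wiener spaces and the spaces generated by the Airy function are all contained isometrically in $L^2(dx)$. The general uniqueness theorems \cite{dB,E} assume in advance that the two chains have the same growth, in the sense that quotients of their elements are of bounded type. As far as we know, the other chains have not been described even for Lebesgue measure. They cannot be ignored in limit theorems, as the Airy kernel of random matrix theory shows.

In this article we determine all chains consisting of functions of finite order. We assume that $\sigma$ has polynomial growth and that its density has a finite logarithmic integral at each unbounded end of the support. Apart from finite dimensional spaces and spaces of minimal type, which are described separately, every space then has growth $e^{u(z)}$, where
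\begin{equation}
u(z)=\Im P(x+i|y|)\qquad\text{or}\qquad u(z)=\Im P(\sqrt{\pm z}),\quad\Im\sqrt{\pm z}\ge0.\label{intro}
\end{equation}
Here $P$ is a real polynomial, of odd degree in the first case and odd in the second. We decide exactly which $P$ occur, and we show that the chains correspond to the polynomials $P$ modulo their linear terms (Theorem \ref{t1}). The chain of \cite{K2,LW,ELW} is the one for which $P$ is linear.

For a power spectral function the description is exact (Theorem \ref{t2}). An infinite dimensional space consists of all entire $F\in L^2(\sigma)$ with $|F(z)|\le C(1+|z|)^Ne^{u(z)}$, and its kernel is built from a solution of a linear differential system with rational coefficients. For Lebesgue measure the possible orders, finite dimensional spaces included, are
\[
1,\ \tfrac32,\ 2,\ 3,\ \tfrac72,\ 4,\ 5,\ \tfrac{11}2,\ 6,\ \dots
\]
In place of the continuity theorem we obtain a compactness theorem which needs no uniform bound on the spectral measures at infinity (Theorem \ref{t3}).

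As an application we find all non-degenerate local limits of unitary ensembles with smooth potentials, at any point and on any power scale (Theorem \ref{t4}). Many individual limits are known. Besides the sine, Airy and Bessel kernels there are the kernels found at singular points of analytic potentials \cite{DKMVZ,BI,CK,CV,BL}; see the surveys \cite{Ku,Lu2}. Those results start from a prescribed behavior of the equilibrium measure. Lubinsky \cite{Lu1} showed that limits in the bulk are kernels of de Branges spaces. Theorem \ref{t4} assumes nothing about the equilibrium measure, and nothing about the weight away from the point except that the ensemble is defined.

The main step is a lower bound on the real axis (Proposition \ref{p1}), which combines an orthogonality relation with the classical Laguerre--Borel count of critical points. Several other tools are borrowed. The spaces attached to (\ref{intro}) are Toeplitz kernels in the sense of Makarov--Poltoratski \cite{MP} (see also Suzuki \cite{S}), and Lemma \ref{l3} is a standard construction of that theory. That a constant jump leads to a differential equation is the basic idea of the isomonodromy method \cite{FIK}. The normality argument in Section 6 is in the spirit of the theorems of Laguerre and Lindwart--P\'olya.

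\section{Preliminaries}

We write $z=x+iy$, $\zeta=\xi+i\eta$ and $F^\#(z)=\overline{F(\bar z)}$. The upper half plane is $\C_+$, and $\Pi_k$ is the space of polynomials of degree less than $k$. Rays start at the origin. The constants $C,c,N$ may change from line to line.

A \emph{de Branges space} is a Hilbert space $\cH\ne\{0\}$ of entire functions with continuous point evaluations, on which $F\mapsto F^\#$ is an isometry, and such that
\[
F\in\cH,\ F(\lambda)=0\quad\Longrightarrow\quad\frac{F}{z-\lambda}\in\cH,\quad\Big\|\frac{z-\bar\lambda}{z-\lambda}F\Big\|=\|F\|.
\]
Real $\lambda$ are allowed here, so the elements have no common zero. We say that $\cH$ is \emph{in} $L^2(\sigma)$ if its norm is the norm $\|\cdot\|_\sigma$ of $L^2(\sigma)$. The \emph{order} of $\cH$ is the supremum of the orders of its elements. We use the following facts from \cite[Theorems 19, 22, 23, 35]{dB}.

\smallskip\noindent(B.1) The de Branges spaces are exactly the spaces with a reproducing kernel $K(z,\bar\lambda)$ of the form
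\[
K(z,\lambda)=\frac{B(z)A(\lambda)-A(z)B(\lambda)}{z-\lambda},
\]
where $A,B$ are real entire functions without common zeros and $\Im(B/A)>0$ in $\C_+$. Their zeros are real and simple. The pair $(A,B)$ may be transformed by any matrix of $SL_2(\R)$.

\smallskip\noindent(B.2) The functions $A/(z-t)$, where $t$ runs over the zeros of $A$, are mutually orthogonal elements of $\cH$. Only multiples of $A$ can be orthogonal to all of them. Since $A-iB\notin\cH$, the pair can be chosen so that they span $\cH$.

\smallskip\noindent(B.3) If two de Branges spaces are contained isometrically in a third one, then one of the two contains the other.

\smallskip
The functions $A,B$ are linear combinations of $(z\mp i)K(z,\pm i)$. Hence their orders do not exceed that of $\cH$, and for $\cH$ in $L^2(\sigma)$ we have
\begin{equation}
\int\frac{A^2+B^2}{1+x^2}\,d\sigma<\infty.\label{AB}
\end{equation}
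By (B.2), $\dim\cH=\infty$ if and only if $A$ has infinitely many zeros. Again by (B.2), a finite dimensional space of finite order is $e^{-Q}\Pi_k$ as a set, with a real polynomial $Q$.

If $g\not\equiv0$ is analytic in $\C_+$ and $\Im g\ge0$, then
\begin{equation}
|g(z)|^{\pm1}\le C(1+|z|^2)/y.\label{herg}
\end{equation}
If $\int|h(t)|(1+t^2)^{-1}dt<\infty$, the Poisson integral $\cP[h]$ satisfies
\begin{equation}
\cP[h](\zeta)=o(|\zeta|)\ \text{ on rays in }\C_+,\qquad\iint_{|\zeta|<r,\ \eta>0}|\cP[h]|\,d\xi\,d\eta=o(r^3).\label{poi}
\end{equation}
The second estimate holds because the Poisson kernel with pole $t$ has integral at most $Cr^3/(r^2+t^2)$ over the half disc. We denote by $N^+$ the Smirnov class of $\C_+$, which consists of the quotients of bounded analytic functions by outer functions. Its elements with square integrable boundary values form the Hardy space $H^2$.

\begin{lemma}\label{l1}
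Let $d\ge0$, and let $u$ be a real function such that $|u(z)-u(z')|\le C$ whenever $|z|$ is large and $|z-z'|\le2|z|^{-d}$. Suppose an entire function $F$ satisfies $|F|\le C|z|^N|y|^{-k}e^u$ for large $|z|$, with $N$ real and $k$ a positive integer. Then $|F|\le C'|z|^{N+kd}e^u$ for large $|z|$.
\end{lemma}

\begin{proof}
Set $r=|z|^{-d}$. Only the case $|y|<r/2$ needs a proof. Apply the maximum principle to $F(s)((s-x)^2-r^2)^k$ on the disc $|s-x|\le r$. On its boundary $|(s-x)^2-r^2|=2r|\Im s|$.
\end{proof}

Let $\sigma$ be a measure on $\R$, and let $w$ be the density of its absolutely continuous part. We call $\sigma$ \emph{thick} at the end $\pm\infty$ if
\[
\int_R^\infty\frac{\log^-w(\pm x)}{x^{3/2}}\,dx<\infty\qquad\text{for some }R>0.
\]
This is the Szeg\H{o} condition in the form appropriate to strings. Denote by $\cT$ the set of measures with the following properties.

\smallskip\noindent(T.1) $\int(1+|x|)^{-N}d\sigma<\infty$ for some $N$.

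\noindent(T.2) The support is unbounded, and $\sigma$ is thick at each end at which the support is unbounded.

\smallskip
Fix $\sigma\in\cT$. Let $\chi(\zeta)$ be one of the maps $\zeta,\ \zeta^2,\ -\zeta^2$. We always require that $\sigma$ be thick at every end reached by $\chi(\R)$. For a real polynomial $P$ set
\[
\cH(\chi,P)=\left\{F\text{ entire};\ F\in L^2(\sigma),\ \ (F\circ\chi)e^{iP}\in N^+,\ \ (F^\#\circ\chi)e^{iP}\in N^+\right\}.
\]
The pair $(\chi,P)$ is \emph{admissible} if $P(0)=0$, the leading coefficient of $P$ is positive, and one of the following holds.

\smallskip\noindent(I) $\chi=\zeta$ and $\deg P$ is odd.

\noindent(II) $\chi=\pm\zeta^2$ and $P$ is an odd polynomial. If $\sigma$ is thick at both ends, then in addition $\deg P\equiv3\pmod4$.

\smallskip
For an admissible pair, and also for $P=0$, we define
\begin{equation}
u(z)=\Im P(\zeta),\qquad\text{where }\Im\zeta\ge0\text{ and }\chi(\zeta)\in\{z,\bar z\}.\label{u}
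\end{equation}
This is the function (\ref{intro}). It vanishes on $\chi(\R)$ and is bounded above on $\supp\sigma$.

\begin{lemma}\label{l2}
$\cH(\chi,P)$ is either $\{0\}$ or a de Branges space in $L^2(\sigma)$. Its elements satisfy $\log|F(\chi(\zeta))|\le C|\zeta|^{\deg P}+o(|\zeta|)$, where the first term is absent if $P=0$.
\end{lemma}

\begin{proof}
The set is invariant under $F\mapsto F^\#$. It is invariant under division as well, because the quotient of an element of $N^+$ by a polynomial lies in $N^+$ if it is analytic in $\C_+$.

Let $\sigma_1=\sigma+1_{[-R,R]}dx$, with density $w_1$. For large $R$ there is an outer function $O$ with $|O|^2=(w_1\circ\chi)|\chi'|$ on $\R$. For $F\in\cH(\chi,P)$ the function $O\cdot(F\circ\chi)e^{iP}$ is in $H^2$, with norm at most $\sqrt2\|F\|_{\sigma_1}$. Hence
\begin{equation}
|F(\chi(\zeta))|\le C\|F\|_{\sigma_1}\,\eta^{-1/2}|O(\zeta)|^{-1}e^{\Im P(\zeta)},\qquad\zeta\in\C_+,\label{point}
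\end{equation}
and the same holds for $F^\#$. By (\ref{poi}) the logarithm of the right side is integrable over half discs. Since $\log|F\circ\chi|$ is subharmonic, $|F|\le C\|F\|_{\sigma_1}$ on every compact set. As $H^2$ is complete, so is $\cH(\chi,P)$ in the norm $\|\cdot\|_{\sigma_1}$.

This norm is equivalent to $\|\cdot\|_\sigma$. Indeed, suppose $\|F_n\|_{\sigma_1}=1$ and $\|F_n\|_\sigma\to0$. A subsequence converges locally uniformly. Its limit vanishes $\sigma$-a.e., hence identically, and so $\|F_n\|_{\sigma_1}\to0$ along it, a contradiction.

Finally, $\log|F\circ\chi|\le\Im P+\cP[\log^+|F\circ\chi|]$ in $\C_+$, and likewise for $F^\#$. Averaging over the disc with center $\zeta$ and radius $|\zeta|$ and using (\ref{poi}) gives the growth estimate.
\end{proof}

\begin{lemma}\label{l3}
If $(\chi,P)$ is admissible, then $\cH(\chi,P)$ is infinite dimensional and has order $\deg P/\deg\chi$. It is not contained in $\cH(\chi,P-\epsilon\zeta)$ for any $\epsilon>0$.
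\end{lemma}

\begin{proof}
Let $n(t)$ be the integer nearest to $P(t)/\pi$, and set
\[
h(\zeta)=\int_{\R}\Big(\frac{P(t)}\pi-n(t)\Big)\Big(\frac1{t-\zeta}-\frac t{1+t^2}\Big)dt,\qquad\Phi=e^{h-iP}
\]
in $\C_+$. Since $|\Im h|\le\pi/2$, the function $e^h$ is outer and satisfies (\ref{herg}). The imaginary part of $h-iP$ is bounded on bounded sets and has boundary values $-\pi n(t)$. By reflection $\Phi$ extends to a real meromorphic function. It has a simple zero where $n$ jumps up, a simple pole where $n$ jumps down, and no other zeros or poles. There are infinitely many zeros and finitely many poles.

So for any $L$ there is a real rational function $\Omega=O(|\zeta|^{-L})$, with real zeros and poles, such that $\Omega\Phi$ is entire. If $P$ is odd, then $h(-\bar\zeta)=\overline{h(\zeta)}$, so $\Phi$ is even, and we take $\Omega$ even. In either case $F\circ\chi=\Omega\Phi$ defines a real entire function $F$. Given $N$, Lemma \ref{l1} shows that $|F|\le C(1+|z|)^{-N}e^u$ if $L$ is large. By (T.1) we can therefore arrange that $F\in L^2(\sigma)$.

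Now $F$ has infinitely many zeros, and $(F\circ\chi)e^{iP}=\Omega e^h$ is outer. The assertions follow from these two facts and Lemma \ref{l2}.
\end{proof}

\begin{lemma}\label{l4}
Let $(\chi_1,P_1)$, $(\chi_2,P_2)$ be admissible, and suppose their spaces have a non-zero element in common. Then $\chi_1=\chi_2$ and $P_1-P_2$ is a multiple of $\zeta$.
\end{lemma}

\begin{proof}
For $z\in\C_+$ let $\zeta_j(z)$ be $z$, $z^{1/2}$ or $iz^{1/2}$ according as $\chi_j$ is $\zeta$, $\zeta^2$ or $-\zeta^2$. Set $\theta_j=-iP_j\circ\zeta_j$. If $F$ is the common element, both functions $Fe^{-\theta_j}$ are of bounded type in $\C_+$. Hence $\Re(\theta_1-\theta_2)$ is a difference of positive harmonic functions, and is $O(|z|)$ on each ray. Thus $\theta_1-\theta_2$ contains no power of $z$ higher than the first. This proves the lemma when $\chi_1=\chi_2$.

If $\chi_1\ne\chi_2$, then $\sigma$ is thick at both ends, so one of the $\theta_j$ contains a power $z^{k/2}$ with $k\ge3$ odd. The coefficient of such a power is zero for $\chi=\zeta$, imaginary for $\chi=\zeta^2$, and real for $\chi=-\zeta^2$. It cannot cancel in $\theta_1-\theta_2$, a contradiction.
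\end{proof}

\section{Estimates between zeros}

For a space in $L^2(\sigma)$ the function $A$ may be extremely small on a half line, as the Airy function is. We show that this cannot happen on a half line which contains infinitely many zeros.

Call a bounded interval between consecutive zeros of $F$ \emph{exceptional} if it contains points $x'<x<x''$ with
\[
|F(x)|<\min\{|F(x')|,|F(x'')|\}.
\]
The next lemma is a form of the Laguerre--Borel theorem. Here and below $p$ is a positive integer.

\begin{lemma}\label{l5}
A real entire function $F$ of order less than $2p$ with only real zeros has fewer than $p$ exceptional intervals.
\end{lemma}

\begin{proof}
Suppose there are $p$ of them. They remain exceptional for a large partial product $F_1$ of the Hadamard factorization. We have $F_1=e^Qq$, where $\deg Q\le2p-1$ and $q$ is a polynomial with real zeros, say $n$ distinct ones. The rational function $F_1'/F_1$ has at most $n+2p-2$ zeros. But it has a zero in each of the $n-1$ intervals between zeros of $q$, and at least three in an exceptional one. This gives $n+2p-1$ zeros.
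\end{proof}

\begin{proposition}\label{p1}
Let $\sigma\in\cT$ and let $\cH$ be a de Branges space of finite order in $L^2(\sigma)$. Suppose the zero set $Z$ of $A$ is unbounded above. Then $\sigma$ is thick at $+\infty$, and
\begin{equation}
|A(x)|\ge cx^{-N}\min\{1,\dist(x,Z)\}^4\label{low}
\end{equation}
for large $x$. Moreover
\begin{equation}
\int_1^\infty\frac{\big|\log|A(x)|\big|}{x^{3/2}}\,dx<\infty.\label{logint}
\end{equation}
The corresponding statements hold at $-\infty$.
\end{proposition}

\begin{proof}
Choose $R\ge1$ with $c_0=\int_{[-R,R]}A^2d\sigma>0$. For consecutive zeros $s<t$ larger than $R$, (B.2) gives
\[
\int\frac{A(x)^2}{(1-x/s)(1-x/t)}\,d\sigma(x)=0.
\]
The integrand is non-negative outside $(s,t)$ and is at least $A^2/4$ on $[-R,R]$. Hence its modulus has integral at least $c_0/4$ over $(s,t)$. In particular $\supp\sigma$ is unbounded above, so $\sigma$ is thick at $+\infty$. By (T.1) there are $c_1>0$ and a positive integer $N_1$, independent of $s,t$, such that
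\begin{equation}
\frac{A(x)^2}{|1-x/s|\,|1-x/t|}\ge c_1^2x^{-2N_1}\qquad\text{for some }x\in(s,t).\label{peak}
\end{equation}

Let $2p$ exceed the order of $\cH$. For a set $S$ of at most $4p$ zeros larger than $R$, define
\[
F_S(z)=z^{N_1+4p}A(z)\prod_{\tau\in S}(1-z/\tau)^{-1}.
\]
Note that $|1-x/\tau|\le x$ for $x,\tau\ge1$. So (\ref{peak}) shows that if $S$ contains two consecutive zeros of $A$, then $|F_S|\ge c_1$ at some point between them.

For large $x$ let $S(x)$ consist of the four consecutive zeros $t_{-1}<t_0\le x<t_1<t_2$. We claim that
\begin{equation}
|F_{S(x)}(x)|\ge2^{-4p}c_1\qquad\text{for all large }x.\label{claim}
\end{equation}
Otherwise choose points $x_1<\dots<x_p$ at which (\ref{claim}) fails, so far apart that $\min S(x_{j+1})>2\max S(x_j)$ and that a further zero lies between $S(x_j)$ and $S(x_{j+1})$. Let $S$ be the union of the sets $S(x_j)$. For $\tau\in S\setminus S(x_j)$ we have $|1-x_j/\tau|\ge1/2$, hence $|F_S(x_j)|<c_1$. Write $S(x_j)=\{t_{-1},\dots,t_2\}$. The function $F_S$ has no zero in $[t_{-1},t_2]$, and $|F_S|\ge c_1$ at a point of $(t_{-1},t_0)$ and at a point of $(t_1,t_2)$. So the points $x_j$ lie in $p$ distinct exceptional intervals of $F_S$. This contradicts Lemma \ref{l5}, and (\ref{claim}) is proved.

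For $\tau\in S(x)$ we have
\[
|1-x/\tau|\ge\frac{|\tau-x|}{x+|\tau-x|}\ge\frac{\min\{1,\dist(x,Z)\}}{x+1},
\]
so (\ref{claim}) implies (\ref{low}).

For $\delta\le1$ the set of $x\in[r,2r]$ with $\dist(x,Z)<\delta$ has measure at most $\min\{r,C\delta r^{2p}\}$. Therefore (\ref{low}) yields $\int_r^{2r}\log^-|A|\,dx=O(r\log r)$, which bounds the negative part in (\ref{logint}). For the positive part use (\ref{AB}), thickness and
\begin{equation}
2\log^+|A|\le\frac{A^2w}{1+x^2}+\log(1+x^2)+\log^-w.\label{plus}
\end{equation}
\end{proof}

\section{The chains of a spectral measure in $\cT$}

\begin{theorem}\label{t1}
Let $\sigma\in\cT$.

\noindent$(1)$ For each admissible pair, $\cH(\chi,P)$ is an infinite dimensional de Branges space in $L^2(\sigma)$ of order $\deg P/\deg\chi$.

\noindent$(2)$ Every de Branges space $\cH$ of finite order in $L^2(\sigma)$ is of one of the following kinds.
\begin{enumerate}
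\item[(a)] $\cH=e^{-Q}\Pi_k$ with a real polynomial $Q$.
\item[(b)] $\cH\subset\cH(\chi,0)$ for some $\chi$. Its elements are then of minimal exponential type.
\item[(c)] There is a unique admissible pair such that, for all small $\epsilon>0$,
\[
\cH(\chi,P-\epsilon\zeta)\subset\cH\subset\cH(\chi,P).
\]
\end{enumerate}
$(3)$ Two spaces of kind $(\mathrm c)$ are nested if and only if they have the same $\chi$ and their polynomials differ by a multiple of $\zeta$.
\end{theorem}

\begin{proof}
Part (1) is contained in Lemmas \ref{l2} and \ref{l3}.

For (2), choose $(A,B)$ so that the functions $A/(z-t)$ span $\cH$. If $A$ has finitely many zeros we are in case (a). Otherwise choose $\chi$ so that $\chi(\R)$ is the union of those closed half lines which contain infinitely many zeros. By Proposition \ref{p1}, $\sigma$ is thick at the corresponding ends. The function $\cA=A\circ\chi$ has finitely many non-real zeros, and by (\ref{logint})
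\[
\int_{\R}\frac{\big|\log|\cA(\xi)|\big|}{1+\xi^2}\,d\xi<\infty.
\]

Let $b$ be the finite Blaschke product formed with the zeros of $\cA$ in $\C_+$. The function $\log|\cA/b|-\cP[\log|\cA|]$ is harmonic in $\C_+$ and tends to $0$ at every real point. This includes the real zeros $t$ of $\cA$, because $\log|\zeta-t|$ is its own Poisson integral. By reflection the function is harmonic in $\C$. Its modulus has integral $O(r^N)$ over $|\zeta|<r$, by Jensen's formula and (\ref{poi}). So it is a harmonic polynomial vanishing on $\R$. Thus
\begin{equation}
\log|\cA|=\Im P+\log|b|+\cP[\log|\cA|]\qquad\text{in }\C_+\label{rep}
\end{equation}
for a real polynomial $P$ with $P(0)=0$. In other words $\cA e^{iP}/b$ is outer. Hence the functions $A/(z-t)$ belong to $\cH(\chi,P)$, and they do not belong to $\cH(\chi,P-\epsilon\zeta)$ for any $\epsilon>0$. By Lemma \ref{l2}, $\cH\subset\cH(\chi,P)$. If $P=0$ we are in case (b).

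Suppose $P=a\zeta^k+\cdots$ with $a\ne0$ and $k\ge1$. We show that $(\chi,P)$ is admissible. By (\ref{rep}) and (\ref{poi}),
\[
r^{-k}\log|\cA(r\zeta)|\to a\Im(\xi+i|\eta|)^k\qquad\text{in }L^1_{\rm loc}(\C)
\]
as $r\to\infty$. Taking Laplacians, we obtain the vague convergence
\begin{equation}
r^{-k}\sum_{\cA(\tau)=0}\delta_{\tau/r}\to\frac{ak}\pi\,\xi^{k-1}d\xi.\label{count}
\end{equation}
The limit must be non-negative, so $k$ is odd and $a>0$.

Let now $\chi=\pm\zeta^2$. Then $|\cA|$, $|b|$ and $\cP[\log|\cA|]$ are invariant under $\zeta\mapsto-\bar\zeta$. So is $\Im P$, which means that $P$ is odd. By (\ref{rep}),
\[
\log|\cA(i\eta)|\sim(-1)^{(k-1)/2}a\eta^k\qquad\text{as }\eta\to\infty.
\]
If $\sigma$ is thick at the other end too, (\ref{plus}) gives $\int_1^\infty\eta^{-2}\log^+|\cA(i\eta)|\,d\eta<\infty$. This forces $k\equiv3\pmod4$. Hence the pair is admissible.

For small $\epsilon>0$ the pair $(\chi,P-\epsilon\zeta)$ is also admissible. Both $\cH$ and $\cH(\chi,P-\epsilon\zeta)$ are contained isometrically in $\cH(\chi,P)$, and the first is not contained in the second. Now (B.3) gives the inclusions in (c).

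If a second admissible pair gives such inclusions, Lemma \ref{l4} shows that it is $(\chi,P+t\zeta)$, and by symmetry we may assume $t\ge0$. If $t>0$, then $\cH(\chi,P+(t-\epsilon)\zeta)\subset\cH(\chi,P)$ for small $\epsilon$, contrary to Lemma \ref{l3}. This proves (2).

In (3) the necessity is Lemma \ref{l4}. Conversely, under the stated condition both spaces lie in $\cH(\chi,P+t\zeta)$ for large $t$, and (B.3) applies.
\end{proof}

\begin{corollary}\label{c1}
In case $(\mathrm c)$ the number of zeros of $A$ in $[-r,r]$ is asymptotic to $cr^{\deg P/\deg\chi}$ with $c>0$. If $\supp\sigma\subset[0,\infty)$, then for every space of finite order in $L^2(\sigma)$ this number is either $o(r^{1/2})$ or asymptotic to $cr^{k/2}$ with $k$ odd.
\end{corollary}

\begin{proof}
Use (\ref{count}), which for $P=0$ holds with $k=1$ and $a=0$. The choice of $(A,B)$ does not matter, since the zeros for different choices interlace.
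\end{proof}

For a string the zeros of $A$ are the eigenvalues on $(-\infty,a]$ with the Dirichlet condition at $a$. Thus, for solutions of finite order, a spectral measure in $\cT$ allows no eigenvalue growth above $r^{1/2}$ other than $r^{3/2},r^{5/2},\dots$

\begin{remark}
Some lower bound on $\sigma$ is needed. A Paley--Wiener space multiplied by $e^{z^2}$ is an infinite dimensional space of order $2$ in $L^2(e^{-2x^2}dx)$.
\end{remark}

\section{Power spectral functions}

From now on $\sigma$ is a \emph{power measure}:
\[
d\sigma=\left(c_+1_{\{x>0\}}+c_-1_{\{x<0\}}\right)|x|^{\alpha-1}dx,\qquad\alpha>0,\quad c_\pm\ge0,\quad c_++c_->0.
\]
It belongs to $\cT$. Set $\kappa=\alpha-1$. In (\ref{point}) we may now use $\sigma$ in place of $\sigma_1$, with $O=\zeta^{(\alpha\deg\chi-1)/2}$. Note that $|\zeta|/\eta\le2|z|/|y|$ for $z=\chi(\zeta)$, and that an element of $H^2$ is $o(\eta^{-1/2})$ as $\eta\to\infty$. So if the pair is admissible or $P=0$, every $F\in\cH(\chi,P)$ satisfies
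\begin{equation}
|F|\le C|z|^{1-\alpha/2}|y|^{-1}e^u,\qquad F=o\big(|z|^{-\alpha/2}e^u\big)\ \text{ on non-real rays}.\label{pw}
\end{equation}
By Lemma \ref{l1} it follows that $\cH(\chi,0)=\{0\}$. Analytic functions of polynomial growth in $\C_+$ belong to $N^+$, so for admissible pairs we also obtain
\begin{equation}
\cH(\chi,P)=\left\{F\text{ entire};\ F\in L^2(\sigma),\ |F|\le C(1+|z|)^Ne^u\text{ for some }C,N\right\}.\label{explicit}
\end{equation}

Let $\cH$ be a de Branges space in $L^2(\sigma)$. Write $v=(v_1,v_2)^T=(A,B)^T$ and
\[
G(z)=\int v(x)v(x)^T\Big(\frac1{x-z}-\frac x{1+x^2}\Big)d\sigma(x),\qquad c_R(z)=\int_{-R}^R\frac{d\sigma(x)}{x-z}.
\]
The first integral converges by (\ref{AB}). The next lemma constructs the analogue of the Weyl solution.

\begin{lemma}\label{l6}
There is $f=(f_1,f_2)^T$, analytic in $\C\setminus\R$ with $f^\#=f$, such that $fv^T-G$ is a constant real matrix and $Af_2-Bf_1=1$. The function $f-c_Rv$ is analytic in $|z|<R$.
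\end{lemma}

\begin{proof}
Set $\tilde v=(-B,A)^T$, so that $K(z,\lambda)=v(z)^T\tilde v(\lambda)/(z-\lambda)$. The identity $\int K(x,z)K(x,\lambda)\,d\sigma(x)=K(z,\lambda)$ reads
\[
\tilde v(z)^T\big(G(z)-G(\lambda)\big)\tilde v(\lambda)=v(z)^T\tilde v(\lambda)=-\tilde v(z)^Tv(\lambda).
\]
With $g=G\tilde v-v/2$ this becomes $g(z)^T\tilde v(\lambda)=\tilde v(z)^Tg(\lambda)$. The values of $\tilde v$ span $\C^2$, so $g=S\tilde v$ for a unique constant matrix $S$. The same identity shows that $S$ is symmetric, and $g^\#=g$ shows that it is real.

Let $J=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$, so that $v=J\tilde v$. Then $(G-S-J/2)\tilde v=0$, hence
\[
G-S-J/2=fv^T
\]
for a unique $f$. Comparing the two off-diagonal entries gives $Af_2-Bf_1=1$. Finally, $G-c_Rvv^T$ is analytic in $|z|<R$ and $v$ never vanishes. This gives the last assertion.
\end{proof}

\begin{proposition}\label{p2}
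If $\cH$ has finite order, there is a real polynomial matrix $U$ with trace $-\kappa$ such that both $v$ and $z^{-\kappa}f$ solve
\begin{equation}
z\Psi'(z)=U(z)\Psi(z).\label{ode}
\end{equation}
\end{proposition}

\begin{proof}
Let $Y$ be the matrix with columns $v,f$, so that $\det Y=1$. Set $\Lambda=\operatorname{diag}(0,\kappa)$ and
\[
U=(zY'-Y\Lambda)Y^{-1}.
\]
We only have to show that $U$ is a polynomial.

For $s>0$ we have $c_R(sz)=s^\kappa c_{R/s}(z)$. Differentiating at $s=1$, we see that $zc_R'-\kappa c_R=-R\,\partial c_R/\partial R$, which is analytic in $|z|<R$. In this disc
\[
Y=T\begin{pmatrix}1&c_R\\0&1\end{pmatrix},\qquad U=zT'T^{-1}+T\begin{pmatrix}0&zc_R'-\kappa c_R\\0&-\kappa\end{pmatrix}T^{-1},
\]
where $T$ is analytic with $\det T=1$ by Lemma \ref{l6}. Hence $U$ is entire.

The entries of $U$ are linear combinations of the functions
\[
f_jv_i,\qquad zf_jv_i'=z\,\frac{v_i'}{v_i}\,f_jv_i,\qquad zf_j'v_i=z(f_jv_i)'-zf_jv_i'.
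\]
Up to a constant, $f_jv_i$ is an entry of $G$. Since $v_i$ has finite order and real zeros, its Hadamard factorization gives $|v_i'/v_i|\le C(1+|z|)^N/|y|$. So $|U|\le C(1+|z|)^N/y^2$, and $U$ is a polynomial by Lemma \ref{l1}.
\end{proof}

\begin{theorem}\label{t2}
Let $\sigma$ be a power measure. The de Branges spaces of finite order in $L^2(\sigma)$ are exactly the following.
\begin{enumerate}
\item[(i)] The spaces $e^{-Q}\Pi_k$, where $k\ge1$ and $Q$ is a real polynomial with $e^{-Q}\in L^2(\sigma)$.
\item[(ii)] The spaces $(\ref{explicit})$, where $(\chi,P)$ is admissible. Distinct pairs give distinct spaces.
\end{enumerate}
For each of them $(A,B)^T$ solves a system $(\ref{ode})$ with polynomial $U$.
\end{theorem}

\begin{proof}
Case (b) of Theorem \ref{t1} cannot occur, since $\cH(\chi,0)=\{0\}$. It remains to prove that $\cH=\cH(\chi,P)$ in case (c). Take $(A,B)$ as in the proof of that theorem, and let $\zeta=\zeta(z)$ be as in the proof of Lemma \ref{l4}. Fix $j\in\{1,2\}$. By (\ref{rep}), (\ref{poi}), and (\ref{herg}) applied to $B/A$ and to $f_jv_j$, we have on every ray in $\C_+$
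\begin{equation}
\log|v_j|=u+o(|\zeta|),\qquad\log|f_j|=-u+o(|\zeta|),\qquad f_jv_j=O(|z|).\label{rough}
\end{equation}
We first sharpen the estimate of $f_j$.

Since $v_j$ has infinitely many simple zeros, the off-diagonal entry in the $j$-th row of $U$ is not identically zero. Eliminating the other component from (\ref{ode}), we find that $v_j$ and $z^{-\kappa}f_j$ solve an equation
\[
\psi''+a_1\psi'+a_0\psi=0
\]
with real rational coefficients. Here $a_1=O(1/z)$, because $\operatorname{tr}U$ is constant. Set $W=a_1^2/4+a_1'/2-a_0$. If $W=O(z^{-2})$, then $\infty$ is a regular singular point and $v_j$ is a polynomial, which is false. Hence $W\sim cz^d$ with $c\ne0$ and $d\ge-1$. We can write
\[
\int^z\sqrt W=\theta(z)+\beta\log z+O(1),
\]
where either $\theta$ is a polynomial in $z$ without constant term, or $\theta$ is an odd polynomial in $z^{1/2}$ and $\beta=0$.

Call a ray in $\C_+$ regular if the leading term of $\theta$ has non-zero real part on it. All but finitely many rays are regular. By the Liouville--Green theorem \cite[Chapter 6, \S11]{O}, on a regular ray the equation has two solutions
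\[
W^{-1/4}\exp\Big(-\frac12\int^za_1\pm\int^z\sqrt W\Big)(1+o(1)).
\]
So there is a real $\nu$, independent of the ray, such that every non-zero solution satisfies
\[
|\psi|\asymp|z|^{\nu\pm\Re\beta}e^{\pm\Re\theta}
\]
with one of the two signs.

After changing the sign of $\sqrt W$ if necessary, (\ref{rough}) shows that $\Re(\theta+iP(\zeta))=o(|\zeta|)$ on infinitely many rays. Hence $\theta+iP(\zeta)=o(|\zeta|)$. As $P\ne0$, the form of $\theta$ gives $\theta=-iP(\zeta)$, and so $\Re\theta=u$. Thus $\theta$ is imaginary on $\chi(\R)$. Therefore $W$ is negative far out on $\chi(\R)$, and $\Re\beta=0$. By (\ref{rough}) we now have, on every regular ray,
\[
|v_j|\asymp|z|^\nu e^u,\qquad|f_j|\asymp|z|^{\nu+\kappa}e^{-u},\qquad2\nu+\kappa\le1.
\]
In particular
\begin{equation}
f_j=O\big(|z|^{\alpha/2}e^{-u}\big).\label{sharp}
\end{equation}
By symmetry this holds on the conjugate rays as well.

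Let $F\in\cH(\chi,P)$ and set
\[
\Delta_j(z)=F(z)f_j(z)-\int\frac{F(x)v_j(x)}{x-z}\,d\sigma(x).
\]
The integral converges by (\ref{AB}), and $\Delta_j$ is entire by Lemma \ref{l6}. For large $|z|$ we have $|v_j\Delta_j|\le|y|^{-1}\exp(|z|^N)$. By Lemma \ref{l1}, $v_j\Delta_j$ has finite order, hence so has $\Delta_j$. By (\ref{pw}), (\ref{sharp}) and dominated convergence, $\Delta_j\to0$ on all but finitely many rays. The Phragm\'en--Lindel\"of principle in narrow sectors gives $\Delta_j=0$. Consequently
\[
F(z)=F(z)\big(A(z)f_2(z)-B(z)f_1(z)\big)=\int F(x)K(x,z)\,d\sigma(x).
\]
The right side is the orthogonal projection of $F$ onto $\cH$, so $F\in\cH$.
\end{proof}

\begin{remark}\label{r2}
For Lebesgue measure, $\cH(\zeta,t\zeta)$ is the Paley--Wiener space, and $\cH(-\zeta^2,\frac23\zeta^3)$ is the space of the Airy kernel. Affine changes of $z$ turn the latter into all the spaces $\cH(\pm\zeta^2,a\zeta^3+t\zeta)$. So the kernels of order at most $2$ are the sine, Airy and Hermite kernels. A system such as $(\ref{ode})$ is the hypothesis from which Tracy--Widom \cite{TW} derive differential equations for Fredholm determinants. By Theorem \ref{t2} it holds automatically for power measures and finite order.
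\end{remark}

\section{Compactness}

The continuity theorems of \cite{K2} assume a uniform bound on the spectral measures at infinity, and this keeps the limit in the chain with linear $P$. Here we assume only vague convergence. For a space $\cH$ in $L^2(\sigma)$, where for the moment $\sigma$ is any Radon measure, set
\[
d\rho(x)=K(x,x)\,d\sigma(x).
\]

\begin{lemma}\label{l7}
If $A$ has $k$ zeros in $[-r,r]$, then $\rho([-2r,2r])\ge\frac34(k-1)$.
\end{lemma}

\begin{proof}
Let $t_1,\dots,t_k$ be these zeros. The functions $F=\sum c_jA/(z-t_j)$ with $\sum c_j=0$ form a space of dimension $k-1$. For them $zF=\sum c_jt_jA/(z-t_j)$, so $\|zF\|\le r\|F\|$ by (B.2). Hence $\int_{|x|>2r}|F|^2d\sigma\le\|F\|^2/4$. Now sum over an orthonormal basis of this space.
\end{proof}

For a power measure $\sigma$ denote by $\mathcal K(\sigma)$ the set consisting of the kernels of the spaces (\ref{explicit}) and of the kernels
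\begin{equation}
\sum_{j=0}^{k-1}e_j(z)e_j(\lambda)+\gamma\,e_k(z)e_k(\lambda),\qquad k\ge0,\quad0<\gamma\le1.\label{finite}
\end{equation}
Here $e_0,e_1,\dots$ are obtained by orthonormalizing $e^{-Q},ze^{-Q},\dots$ in $L^2(\sigma)$, with $Q$ as in Theorem \ref{t2}. The order of such a kernel is $\deg P/\deg\chi$ or $\deg Q$ respectively.

\begin{theorem}\label{t3}
Let Radon measures $\sigma_n$ converge vaguely to a power measure $\sigma$, and let $\cH_n$ be a de Branges space of order less than $2p$ in $L^2(\sigma_n)$. Suppose $\rho_n$ converges vaguely to a Radon measure $\rho$ such that $\supp\rho\cap\supp\sigma$ has an accumulation point in $\R$. Then a subsequence of the kernels $K_n$ converges, locally uniformly in $\C^2$, to a kernel of $\mathcal K(\sigma)$ of order at most $2p$.
\end{theorem}

\begin{proof}
We pass to subsequences without comment. Choose the pairs so that $g_n=B_n/A_n$ satisfies $g_n(i)=i$. Then
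\[
g_n(z)=\int\frac{1+tz}{t-z}\,d\nu_n(t),
\]
where $\nu_n$ is a probability measure carried by the zeros of $A_n$ and $\infty$. By Lemma \ref{l7} we may assume that the counting measures of these zeros converge vaguely. The limit has a discrete support $Z$. We may also assume that $\nu_n$ converges weakly on $\R\cup\{\infty\}$. Then $g_n\to g$ locally uniformly in $\C\setminus Z$, with $\Im g>0$ in $\C_+$ and $g'>0$ on $\R\setminus Z$.

\emph{Convergence of the kernels.} Choose a compact interval $I\subset\R\setminus Z$ containing disjoint closed intervals $I_0,\dots,I_{2p}$ whose interiors meet $\supp\rho\cap\supp\sigma$. There are points $x_{n,j}\in I_j$ with
\[
A_n(x_{n,j})^2g_n'(x_{n,j})=K_n(x_{n,j},x_{n,j})=\rho_n(I_j)/\sigma_n(I_j).
\]
So $\log|A_n|$ is bounded at these $2p+1$ separated points, uniformly in large $n$. Its divided difference of order $2p$ is then bounded too. By the mean value theorem and Hadamard's factorization, this divided difference equals
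\[
-\frac1{2p}\sum_{A_n(t)=0}(x_n-t)^{-2p}
\]
for some $x_n\in I$. The zeros stay away from $I$, so $\sum(a-t)^{-2p}\le C$ for a fixed $a\in I$. With the Weierstrass factor $E_{2p-1}$ write
\[
A_n(z)=\pm e^{Q_n(z)}\prod_{A_n(t)=0}E_{2p-1}\Big(\frac{z-a}{t-a}\Big),
\]
where $Q_n$ is real and $\deg Q_n<2p$. The product has modulus at most $\exp(C|z-a|^{2p})$, and the logarithm of its modulus is bounded on $I$. Hence $Q_n$ is bounded at the points $x_{n,j}$, and its coefficients are bounded.

Therefore $A_n\to A\not\equiv0$ locally uniformly, and $A$ has order at most $2p$. By the maximum principle $B_n=g_nA_n\to B=gA$ locally uniformly in $\C$. By (\ref{herg}) and Lemma \ref{l1}, $B$ has order at most $2p$ as well. So $K_n$ converges to the kernel $K\not\equiv0$ formed with $A,B$. Let $\cH$ be the Hilbert space with reproducing kernel $K(z,\bar\lambda)$. Its elements are entire and of order at most $2p$.

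\emph{The norm of $\cH$.} We use two general consequences of $K_n\to K$. First, if $F_n\in\cH_n$ have bounded norms and converge pointwise to $F$, then $F\in\cH$ and $\|F\|_\cH\le\liminf\|F_n\|$. Second, every $F\in\cH$ is a locally uniform limit of $F_n\in\cH_n$ with $\|F_n\|\to\|F\|_\cH$. Both follow by considering finite linear combinations of kernels. The second gives
\[
\|F\|_\sigma\le\|F\|_\cH.
\]

Suppose $F\ne0$ and $F(\lambda)=0$, and take $F_n$ as above. By Hurwitz's theorem $F_n$ has a zero $\lambda_n\to\lambda$. The functions $F_n/(z-\lambda_n)\in\cH_n$ converge locally uniformly to $F/(z-\lambda)$. Their squared moduli have $\sigma_n$-integrals $O(r^{-2})$ over $|x|>r$, uniformly in $n$. So their norms converge to $\|F/(z-\lambda)\|_\sigma$. Thus $F/(z-\lambda)\in\cH$, and its two norms agree.

In particular $A,B$ have no common zero, and $\cH$ is a de Branges space by (B.1). Moreover the non-negative form $\langle\cdot,\cdot\rangle_\cH-\langle\cdot,\cdot\rangle_\sigma$ vanishes whenever one argument lies in
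\[
\mathcal D=\{F\in\cH;\ zF\in\cH\}.
\]

\emph{Identification.} If $\dim\cH=k+1<\infty$, then $\cH=e^{-Q}\Pi_{k+1}$ and $\mathcal D=e^{-Q}\Pi_k$. Hence $K$ is (\ref{finite}) with $\gamma=\|e_k\|_\cH^{-2}$.

If $\dim\cH=\infty$, the closure of $\mathcal D$ is an infinite dimensional de Branges space in $L^2(\sigma)$. By Theorem \ref{t2} it is some $\cH(\chi,P)$. Choose $F_0$ in it with $F_0(0)=1$. Every $F\in\cH$ has the form $F(0)F_0+zF_1$ with $F_1\in\mathcal D$, and it lies in $L^2(\sigma)$. By (\ref{explicit}), $F\in\cH(\chi,P)$. So $\cH=\cH(\chi,P)$ isometrically.
\end{proof}

\section{Application}

Let $\mu_n$ be a measure on $\R$ with infinite support and finite moments up to order $2n-2$. Let $\lambda_1,\dots,\lambda_n$ have a joint law proportional to
\[
\prod_{i<j}(\lambda_i-\lambda_j)^2\prod_{j=1}^nd\mu_n(\lambda_j).
\]
For an absolutely continuous $\mu_n$ these are the eigenvalues of a unitary ensemble. They form a determinantal point process whose kernel is that of $\Pi_n$ in $L^2(\mu_n)$ (see \cite{Ku}). We assume only the local condition
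\begin{equation}
d\mu_n=e^{-nV_n}d\sigma\ \text{ on }(-\tfrac12,\tfrac12),\qquad\sup_n\sup_{|x|<1/2}|V_n^{(2p)}(x)|<\infty,\label{V}
\end{equation}
where $\sigma$ is a power measure. Since $V_n$ may depend on $n$, the case $d\sigma=dx$ covers an arbitrary moving point of observation. Other power measures correspond to hard edges, jumps and root singularities of the weight. For $s_n>0$ set
\[
X_n=\sum_{j=1}^n\delta_{\lambda_j/s_n}.
\]
Call a point process \emph{degenerate} if it is almost surely carried by a fixed closed discrete set. Such limits appear when the window is empty, or when the points cluster on a finer scale.

\begin{theorem}\label{t4}
$(1)$ Assume $(\ref{V})$ and $ns_n^{2p}\to0$. Then every non-degenerate limit in law of a subsequence of $X_n$ is determinantal with respect to $\sigma$, with a kernel in $\mathcal K(\sigma)$ of order at most $2p$.

\noindent$(2)$ Every kernel in $\mathcal K(\sigma)$ arises as such a limit. If its order is $\varrho$, one can take $s_n\asymp n^{-1/\varrho}$ and potentials satisfying $(\ref{V})$ for all $p$.
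\end{theorem}

\begin{proof}
(1) Let $2q_n(x)$ be the Taylor polynomial of degree $2p-1$ of $nV_n(s_nx)$ at $0$. Let $\sigma_n$ be $s_n^{-\alpha}e^{2q_n}$ times the image of $\mu_n$ under $\lambda\mapsto\lambda/s_n$. On $|x|<1/(2s_n)$ its density with respect to $\sigma$ is $\exp O(ns_n^{2p}x^{2p})$, so $\sigma_n\to\sigma$ vaguely. The process $X_n$ is determinantal with respect to $\sigma_n$, with the kernel $K_n$ of $\cH_n=e^{-q_n}\Pi_n$. This space has order less than $2p$, and $\rho_n$ is the mean measure of $X_n$.

The variance of the number of points in a bounded set is at most its mean. Hence along a subsequence converging in law the means are bounded and the counts are uniformly integrable. So $\rho_n$ converges vaguely to the mean measure $\rho$ of the limit. We have $\supp\rho\subset\supp\sigma$, and $\supp\rho$ has an accumulation point because the limit is not degenerate. By Theorem \ref{t3}, $K_n\to K\in\mathcal K(\sigma)$ along a further subsequence. For continuous $h\ge0$ with compact support,
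\[
Ee^{-\int h\,dX_n}=\sum_{k\ge0}\frac1{k!}\int\det[K_n(x_i,x_j)]_{i,j\le k}\prod_{j=1}^k\big(e^{-h(x_j)}-1\big)\,d\sigma_n(x_j).
\]
By Hadamard's inequality the series converges to the same series formed with $K$ and $\sigma$.

(2) Let first $K$ be the kernel of $\cH(\chi,P)$, and take $A$ as in the proof of Theorem \ref{t1}. Let $n$ be the number of zeros $t$ of $A$ in $[-R,R]$. By Corollary \ref{c1}, $n\asymp R^\varrho$. Set
\[
T(z)=A(Rz)\prod_{|t|\le R}(z-t/R)^{-1},\qquad d\mu_n=T^2d\sigma,\qquad s_n=1/R.
\]
Then $X_n$ is determinantal with respect to $\sigma$, with the kernel of the span of the functions $A/(z-t)$, $|t|\le R$. These kernels converge to $K$ as $R\to\infty$.

To check (\ref{V}), note that $T$ has no zeros in the unit disc. By (\ref{explicit}), $|T|\le e^{Cn}$ on $|z|=2$, and hence in that disc. By (\ref{rough}), $|T(i/2)|\ge e^{-Cn}$. Harnack's inequality shows that the harmonic functions $V_n=-(2/n)\log|T|$ are uniformly bounded on $|z|\le3/4$. So each of their derivatives is uniformly bounded on $(-\frac12,\frac12)$.

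Let now $K$ be the kernel (\ref{finite}), and set $s=s_n=n^{-1/\deg Q}$. Let $D$ be a monic polynomial with $n-k-1$ simple zeros in $[2,3]$. Define $\mu_n$ on $[-1,1]$ by requiring that the image of $D^2\mu_n$ under $\lambda\mapsto\lambda/s$ be
\begin{equation}
1_{\{|x|<1/s\}}e^{-2Q}\sigma+bs^{2k}\delta_{1/s},\qquad b\ge0.\label{last}
\end{equation}
Up to a constant $V_n(x)=(2/n)(Q(x/s)+\log|D(x)|)$, so (\ref{V}) holds for all $p$. Complete $\mu_n$ by equal masses at the zeros of $D$. If these masses are large enough, all the zeros are occupied with probability at least $1-1/n$. Given this event, the other $k+1$ points of $X_n$ form the ensemble of the measure (\ref{last}).

The squared norm of $q\in\Pi_{k+1}$ for the measure (\ref{last}) tends to $\|qe^{-Q}\|_\sigma^2+b|q^{(k)}(0)/k!|^2$. Hence the limit of $X_n$ has the kernel (\ref{finite}) with $\gamma=(1+b\ell^2)^{-1}$, where $\ell$ is the leading coefficient of $e^Qe_k$. This takes every value in $(0,1]$.
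\end{proof}

For a smooth potential and any scale $s_n\le n^{-\epsilon}$, the hypotheses of part (1) hold with a large $p$. So $\mathcal K(dx)$ is the complete list of non-degenerate local limits on power scales, for potentials whose derivatives are bounded uniformly in $n$. In particular it contains the kernels found in \cite{BI,CK,CV,BL}. The theorem does not decide which member of the list occurs for a given potential.

\end{document}
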